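\documentclass[letterpaper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm}
\usepackage[noend]{algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{observation}{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cT}{\mathcal{T}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\alg}{\textsc{alg}}
\newcommand{\opt}{\textsc{opt}}

\title{Logarithmic Dependence on Depth and Caterpillar Dimension\\ for Online Multi-level Aggregation: A Forecast-based Approach}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online multi-level aggregation, requests appear at the vertices of a weighted rooted tree. They are served by transmitting subtrees that contain the root, and each transmission costs its weight. A request carries either a deadline (MLAP-D) or a waiting cost (MLAP). The best known competitive ratios for MLAP-D are linear in the depth $D$, in the caterpillar dimension $H$, or in $\log|V|$.

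We improve all three bounds exponentially using randomization. For both MLAP-D and MLAP, we give an algorithm that is $O(\log(H+1))$-competitive against an oblivious adversary. In particular, its ratio is $O(\log D)$ and $O(\log\log|V|)$. By the minimax theorem, it suffices to handle inputs drawn from a known distribution. Each vertex then forecasts its next transmission in a near-optimal offline schedule and serves requests up to a random quantile of the forecast. The resulting algorithm is not computationally efficient. A reduction from caterpillar dimension to depth also gives a deterministic $4H$-competitive algorithm for MLAP-D, improving the ratio $e(4H+2)$ of Turoczy and Lin.
\end{abstract}

\section{Introduction}

Shipments in a supply chain and messages in a network become cheaper when they share part of their route. A planner therefore gains by holding requests back and serving them together, but must do so without knowing what will be requested next. The multi-level aggregation problem of Bienkowski et al.~\cite{BBB20} models this situation when the routes form a tree. Its main open question is how the competitive ratio depends on the tree.

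\subsection{Online Multi-level Aggregation}

A tree $\cT=(V,E)$ with root $r$ and costs $c:V\to\mathbb{R}_{\ge0}$ is known in advance. We write $\cT_v$ for the subtree formed by $v$ and its descendants. The depth $D$ is the largest number of edges on a root-to-leaf path, so $\cT$ has $D+1$ levels.

An instance is a finite collection of requests. Request $\rho$ appears at vertex $v_\rho$ at time $a_\rho$. At any time, after seeing the arrivals of that time, the algorithm may transmit a subtree $T$ containing $r$. This costs $c(T)=\sum_{v\in T}c(v)$ and serves all pending requests located in $T$. There are two variants.
\begin{itemize}
\item In MLAP-D, $\rho$ has a deadline $d_\rho$ and must be served during its \emph{window} $[a_\rho,d_\rho]$.
\item In MLAP, serving $\rho$ at time $t$ adds a waiting cost $\omega_\rho(t)$. The function $\omega_\rho$ is continuous, nondecreasing and unbounded, and $\omega_\rho(a_\rho)=0$.
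\end{itemize}
The deadline or waiting cost function is revealed on arrival. We denote the total costs of the algorithm ALG and of an optimal offline solution OPT by $\alg$ and $\opt$. A randomized algorithm is $R$-competitive (against an oblivious adversary) if $\E[\alg]\le R\cdot\opt$ on every fixed instance.

For MLAP-D, the first ratio was exponential in $D$~\cite{BBB20}. Buchbinder, Feldman, Naor and Talmon~\cite{BFNT17} reduced it to $6(D+1)$, and Turoczy and Lin~\cite{TL25} obtained $e(D+1)$. The best known ratio in terms of depth is the number of levels. It is due to McMahan~\cite{McM21} and was reproved by Ahmadian, Chawla, Kumar, Purohit and Zhang~\cite{ACKPZ26}. In terms of size, Azar and Touitou~\cite{AT20} obtained $O(\log|V|)$. These algorithms are deterministic, and we know of no asymptotically better randomized bound. All known lower bounds are constants.

\subsection{Our Contributions}

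\subsubsection{$O(\log D)$-competitiveness}

Our main result, proved in Section~\ref{sec:depth} and Appendix~\ref{app:reduction}, is that linear dependence on the depth is unnecessary.

\begin{theorem}\label{thm:depth}
MLAP-D and MLAP admit randomized $O(\log(D+2))$-competitive algorithms.
\end{theorem}

The algorithm uses an optimal strategy of a finite but very large zero-sum game determined by the tree. The theorem therefore bounds the competitive ratio and makes no claim of efficiency.

\subsubsection{$O(\log H)$-competitiveness}

Partition $V$ into paths, each descending from some vertex to a leaf. The \emph{caterpillar dimension} $H$~\cite{Mat99} is the least integer for which some such partition has every root-to-leaf path meeting at most $H$ parts. We have $H\le D+1$, and always continuing into a largest child subtree shows that $H\le1+\log_2|V|$. Turoczy and Lin~\cite{TL25} brought this parameter to MLAP-D and proved the ratio $e(4H+2)$. In Section~\ref{sec:cat}, we reduce trees of dimension $H$ to trees with $H$ levels at the loss of a factor $4$. This gives the following two theorems.

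\begin{theorem}\label{thm:cat}
MLAP-D and MLAP admit randomized $O(\log(H+1))$-competitive algorithms. In particular, their randomized competitive ratios are $O(\log\log(|V|+2))$.
\end{theorem}

\begin{theorem}\label{thm:det}
MLAP-D admits a deterministic $4H$-competitive algorithm.
\end{theorem}

For $H=1$, Theorem~\ref{thm:det} matches the deterministic lower bound of $4$ for paths~\cite{BBB21}.

\subsection{High-level Technical Overview}

We discretize time and use the minimax theorem, as in Yao's principle~\cite{Yao77}, to assume that the input comes from a known and arbitrarily correlated distribution. The algorithm can then compute, for each vertex $v$, the conditional distribution of the next time at which a fixed offline schedule transmits $v$. We call this the \emph{forecast} of $v$. Kesselheim, Molinaro, Patton and Singla~\cite{KMPS26} have developed the use of minimax together with the posterior of the offline optimum as a general method for online problems.

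A transmitted vertex $v$ holds a \emph{horizon} and serves the requests in $\cT_v$ that are due before it. Suppose that the horizon is a small constant quantile of the forecast. With constant probability it reaches the next offline transmission of $v$, which pays for the current one. Because the quantile is small, a request served early has probably been served offline already. As a result, $v$ has to choose a horizon only $O(1)$ times per offline transmission, in expectation.

The difficulty is that the horizon of a vertex $w$ must be at least that of each ancestor. Up to $D$ ancestors may choose nearly equal horizons one after another, and each choice may cause another transmission of $w$. We therefore let a vertex choose among $k+1$ equally spaced quantiles according to a truncated geometric distribution. This is the device used to choose radii in low-diameter decompositions~\cite{LS93,Bar96}. If the choice passes the horizon of $w$, then with probability $1/2$ it passes it by forecast mass $\Omega(1/k)$. The exception is when only the last quantile passes it, and that quantile is chosen with probability $2^{-k}$.

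Two facts complete the proof. First, although the mass passed belongs to the forecasts of different ancestors, the corresponding events can be made disjoint within an \emph{epoch} of $w$. An epoch thus has $O(k)$ such steps in expectation. Second, each ancestor gets only $O(1)$ chances per epoch, in expectation, to pass the horizon of $w$. The ratio is then $O(k+D2^{-k})$, and we take $k\approx\log_2D$.

\subsection{Related Work}

\subsubsection{Waiting costs and other online variants}

For MLAP, Azar and Touitou proved the ratios $O(D^2)$~\cite{AT19} and $O(\log|V|)$~\cite{AT20}. Ahmadian et al.~\cite{ACKPZ26} improved the former to twice the number of levels. Constant ratios are known in two different models: Poisson arrivals~\cite{MPRS24}, and the objective in which a service pays only for its longest wait~\cite{LRLT26}. Azar and Iluz~\cite{AI26} study non-monotone waiting costs.

\subsubsection{The offline problem}

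Offline MLAP-D has a $2$-approximation~\cite{BMV09,BBB21}. The schedule that we forecast is the level-by-level $2$-approximation of Bienkowski et al.~\cite{BBB21}. We use it because each of its transmissions is needed for some request window, a property that enters the proof of Lemma~\ref{lem:threats}.

\section{The $O(\log D)$-competitive Algorithm}\label{sec:depth}

This section treats a finite version of the problem, which we call the \emph{slotted problem}. Time consists of slots $1,\dots,N$. An input is a multiset of at most $m$ requests $(v_\rho,a_\rho,d_\rho)$ with integers $1\le a_\rho\le d_\rho\le N$. In slot $t$, the requests with $a_\rho=t$ are revealed, and the algorithm then transmits a rooted subtree or nothing. Each request not served during its window incurs a penalty $\pi>0$. The parameters $N$, $m$ and $\pi$ are known.

\begin{theorem}\label{thm:slotted}
The slotted problem admits a randomized $O(\log(D+2))$-competitive algorithm. The hidden constant is absolute.
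\end{theorem}

Appendix~\ref{app:reduction} derives Theorem~\ref{thm:depth} from this statement.

Fix a distribution $\mu$ on inputs and an optimal solution OPT for each input. We describe an algorithm that knows $\mu$. Probabilities are taken over the input and the independent coins of the algorithm. The \emph{history} of slot $t$ consists of the arrivals and coins of slots $1,\dots,t$, and $\Pr_t$ denotes probability conditioned on it. For an event determined by the input, $\Pr_t$ depends only on the arrivals, so the algorithm can evaluate it before tossing the coins of slot $t$. Stopping times refer to these histories.

\begin{definition}[Trusted, admitted and live requests]
A request $\rho$ is \emph{trusted} in slot $t\in[a_\rho,d_\rho]$ if $\Pr_s(\text{OPT serves }\rho)\ge9/10$ for all $s\in[a_\rho,t]$. It is \emph{admitted} if it is trusted in slot $a_\rho$. It is \emph{live} in slot $t$ if it is trusted in slot $t$ and ALG has not served it in an earlier slot.
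\end{definition}

\begin{definition}[Benchmark]
The sets of slots $S_v$ are defined from the root downwards. Let $S_v$ be an inclusion-minimal subset of $S_{\mathrm{parent}(v)}$ that meets the window of every admitted request in $\cT_v$ served by OPT. For $v=r$, use $\{1,\dots,N\}$ in place of $S_{\mathrm{parent}(v)}$. Ties are broken by a fixed rule, so $S_v$ is a function of the input.
\end{definition}

\begin{definition}[Forecasts and alarms]
Let $e_{v,t}$ be the least element of $S_v\cup\{N+1\}$ greater than $t$. The \emph{alarm} $z_{v,t}$ is the first slot $s>t$ with $\Pr_s(e_{v,t}\le s)\ge4/5$, or $\infty$ if there is none. Define
\[
F_{v,t}(y)=\Pr\nolimits_t(e_{v,t}\le y),\qquad
G_{v,t}(y)=\Pr\nolimits_t(e_{v,t}\le y\text{ and }e_{v,t}\le z_{v,t}).
\]
\end{definition}

Thus $G_{v,t}$ omits the outcomes in which the algorithm comes to believe, wrongly, that $e_{v,t}$ has already occurred. Let $k=\lceil\log_2(D+2)\rceil$. The candidate horizons of $v$ in slot $t$ are
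\[
q_{v,t}(j)=\min\Big\{y: G_{v,t}(y)\ge\frac1{20}+\frac{j}{40k}\Big\},\qquad j=0,\dots,k.
\]

\begin{lemma}\label{lem:candidates}
The candidates exist and lie in $(t,N+1]$. Moreover, $F_{v,t}(q_{v,t}(k)-1)<1/10$.
\end{lemma}

\begin{proof}
We omit the subscripts $v,t$. Let $y\le N+1$ be least with $F(y)\ge1/10$, and let $p=\Pr_t(z<y)$. Conditioning on the history of slot $z$ gives $\frac45p\le F(y-1)<\frac1{10}$, and also
\[
\Pr\nolimits_t(z<y\text{ and }z<e)\le p/5<1/40.
\]
Hence $G(y)>\frac1{10}-\frac1{40}=\frac3{40}$, and so $q(k)\le y$. Finally, $G(t)=0$ gives $q(0)>t$.
\end{proof}

Algorithm~\ref{alg:main} stores a horizon $h_v$ for each vertex. In the call $\textsc{Explore}(v,g)$, the argument $g$ is the horizon of the parent of $v$, or $t+1$ at the root.

\begin{algorithm}[h]
\caption{Algorithm for the slotted problem with input distribution $\mu$}\label{alg:main}
\begin{algorithmic}[1]
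\State $h_v\gets N+1$ for all $v\in V$
\For{$t=1,\dots,N$}
  \State $T\gets\varnothing$; \Call{Explore}{$r,t+1$}; transmit $T$
\EndFor
\Statex
\Procedure{Explore}{$v,g$}
  \State $d\gets$ earliest deadline of a live request in $\cT_v$, or $\infty$ if there is none
  \If{$\min\{d,h_v\}\ge g$} \Return \EndIf
  \State add $v$ to $T$
  \If{$d<h_v$ or $F_{v,t}(h_v)<1/40$}
    \State draw $J_{v,t}\in\{0,\dots,k\}$ independently, with $\Pr(J_{v,t}\ge j)=2^{-j}$ for $0\le j\le k$
    \State $h_v\gets\max\{g,\,q_{v,t}(J_{v,t})\}$
  \Else
    \State $h_v\gets g$
  \EndIf
  \For{each child $u$ of $v$} \Call{Explore}{$u,h_v$} \EndFor
\EndProcedure
\end{algorithmic}
\end{algorithm}

\begin{definition}[Kinds of visits]
A vertex $v$ is \emph{visited} when it is added to $T$. In terms of the value of $h_v$ before the visit, $v$ is \emph{interrupted} if $d<h_v$. It is \emph{expired} if $d\ge h_v$ and $F_{v,t}(h_v)<1/40$. Otherwise it is \emph{pushed}. Visits of the first two kinds are \emph{active}.
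\end{definition}

The analysis has two parts. Section~\ref{sec:upper} compares ALG with the benchmark one vertex at a time.

\begin{lemma}\label{lem:visits}
For every vertex $w$, the expected number of visits to $w$ is $O(k)\cdot\E|S_w|$.
\end{lemma}

Section~\ref{sec:charge} charges the benchmark and the penalties to OPT.

\begin{lemma}\label{lem:opt}
We have $\sum_w c(w)|S_w|\le2\,\opt$. The expected penalty of ALG is at most $10\,\E[\opt]$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:slotted}]
The two lemmas give $\E[\alg]\le R\cdot\E[\opt]$ for some $R=O(k)$ independent of $\mu$. Consider the zero-sum game in which one player chooses a deterministic online algorithm, the other chooses an input, and the first pays $\alg-R\cdot\opt$. Both players have finitely many strategies. Against each mixed strategy $\mu$, some fixing of the coins of Algorithm~\ref{alg:main} pays at most $0$ in expectation. (On histories of probability zero, let it transmit nothing.) By von Neumann's minimax theorem, a single distribution over deterministic online algorithms pays at most $0$ in expectation on every input.
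\end{proof}

We record five observations for use in the proofs. The first is the tower property of conditional expectation.

\begin{observation}\label{obs:tower}
Suppose that each event $A_t$ is determined by the history of slot $t$, and that $\Pr_t(B_t)\ge p$ whenever $A_t$ holds. Then $p\cdot\E|\{t:A_t\}|\le\E|\{t:A_t\text{ and }B_t\}|$.
\end{observation}

\begin{observation}\label{obs:nested}
If $w\in\cT_v$, then $S_w\subseteq S_v$ and $F_{w,t}\le F_{v,t}$. If a request $\rho$ in $\cT_v$ is trusted in slot $t$, then $\Pr_t(S_v\cap[a_\rho,d_\rho]\ne\varnothing)\ge9/10$.
\end{observation}

\begin{observation}\label{obs:private}
For each $s\in S_v$, there is an admitted request in $\cT_v$, served by OPT, whose window meets $S_v$ exactly in $s$.
\end{observation}

Observation~\ref{obs:nested} follows from the definitions, and Observation~\ref{obs:private} is the minimality of $S_v$.

\begin{observation}\label{obs:horizons}
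Between slots, $h_v\le h_w\le N+1$ whenever $w\in\cT_v$. At a visit that is not an interruption, the old horizon is less than $g$, so the horizon increases. The first visit to a vertex is an interruption.
\end{observation}

Indeed, a call $\textsc{Explore}(v,g)$ ends with $h_v\ge g$ whether or not $v$ is visited, and no candidate exceeds $N+1$. A visit requires $\min\{d,h_v\}<g\le N+1$, which gives the other two statements.

\begin{observation}\label{obs:visit}
Suppose that $v$ is visited in slot $t$ and receives horizon $h$. Then every live request in $\cT_v$ with deadline less than $h$ is served in slot $t$. Moreover, $F_{v,t}(h-1)<1/10$ and $F_{v,t}(h)\ge1/40$. If the visit is active, then $F_{v,t}(h)\ge1/20$.
\end{observation}

The first statement holds because the argument $g$ does not decrease along the path to such a request. The horizon $h$ is either $t+1$ or a candidate of $v$ or of an ancestor in slot $t$. The upper bound therefore follows from Lemma~\ref{lem:candidates} and Observation~\ref{obs:nested}. An active visit has $F_{v,t}(h)\ge G_{v,t}(q_{v,t}(0))\ge1/20$. At a pushed visit, $F_{v,t}$ is at least $1/40$ already at the old horizon.

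\subsection{Upper-bounding ALG}\label{sec:upper}

We prove Lemma~\ref{lem:visits}, beginning with the active visits.

\begin{lemma}\label{lem:interrupt}
Suppose that $v$ is interrupted in slot $t$. Let $t'$ be the slot of its previous visit, or $0$ if there is none. Then $\Pr_t(S_v\cap(t',t]\ne\varnothing)\ge4/5$.
\end{lemma}

\begin{proof}
Some live request $\rho$ in $\cT_v$ has a deadline smaller than both $g$ and the old horizon. It arrived after $t'$, since otherwise it would have been live in slot $t'$ and served then, by Observation~\ref{obs:visit}. Under $\Pr_t$, the set $S_v$ meets $[a_\rho,d_\rho]$ with probability at least $9/10$. It meets $(t,d_\rho]$ with probability $F_{v,t}(d_\rho)<1/10$, because $d_\rho$ is less than the new horizon. Hence it meets $[a_\rho,t]$ with probability at least $4/5$.
\end{proof}

\begin{lemma}\label{lem:active}
Let $\alpha$ and $\beta$ be stopping times, possibly infinite, such that $v$ is visited in slot $\alpha$ whenever $\alpha<\infty$. Let $I$ be the set of slots $t$ with $\alpha<t<\beta$. The expected number of active visits to $v$ in $I$ is at most
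\[
40\Pr(\alpha<\infty)+92\,\E|S_v\cap I|.
\]
Consequently, the expected total number of active visits to $v$ is at most $144\,\E|S_v|$.
\end{lemma}

\begin{proof}
Let $X$ and $Y$ count the interruptions and expirations in $I$. The intervals $(t',t]$ of Lemma~\ref{lem:interrupt} are disjoint subsets of $I$. Observation~\ref{obs:tower} therefore gives $\E X\le\frac54\E|S_v\cap I|$.

Consider an expiration in slot $t$ that changes the horizon from $h'$ to $h$. Call it successful if $h'<e_{v,t}\le h$. Its conditional probability of success is $F_{v,t}(h)-F_{v,t}(h')\ge1/40$. Let $t_1<t_2$ be consecutive successful expirations in $I$. If $S_v$ misses $(t_1,t_2]$, then $e_{v,t_1}=e_{v,t_2}$. The horizon is at least this value after slot $t_1$ and below it before slot $t_2$, so an interruption lies between them. The number of successes is thus at most $\mathbf 1[\alpha<\infty]+|S_v\cap I|+X$. By Observation~\ref{obs:tower},
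\[
\E Y\le40\Pr(\alpha<\infty)+90\,\E|S_v\cap I|,
\]
which proves the first statement.

For the second, let $\alpha$ be the first visit and let $\beta=\infty$. Lemma~\ref{lem:interrupt} gives $\Pr(\alpha<\infty)\le\frac54\E|S_v|$. Including the first visit, the total is at most $(41\cdot\frac54+92)\E|S_v|\le144\,\E|S_v|$.
\end{proof}

For the rest of this subsection, fix a vertex $w$.

\begin{definition}[Epochs, inner visits and sources]
We divide the visits to $w$ into consecutive \emph{epochs}. The \emph{base} of an epoch is the horizon that $w$ receives at the first visit of the epoch. A visit starts a new epoch if it is active, or if its slot is at least the base of the current epoch. All other visits are \emph{inner}. The \emph{source} of an inner visit is the highest vertex on the $r$-$w$ path that ends the slot with the same horizon as $w$. Let $M$ be the number of epochs.
\end{definition}

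Consider an epoch with visits in slots $t_0<t_1<\dots<t_\ell$, and let $y_i$ be the horizon of $w$ after slot $t_i$. Inner visits are pushed, so
\begin{equation}\label{eq:epoch}
t_0<t_1<\dots<t_\ell<y_0<y_1<\dots<y_\ell.
\end{equation}
For $i\ge1$, let $v_i$ be the source of visit $i$. All vertices on the $v_i$-$w$ path are visited in slot $t_i$ and receive horizon $y_i$. The vertex $v_i$ was called with $g<y_i$; if $v_i=r$, this is because $t_i+1\le y_0$. Hence $v_i$ is active, it is a proper ancestor of $w$, and $y_i$ is the candidate that it drew.

\begin{lemma}\label{lem:epochs}
$\E M\le5800\,\E|S_w|$.
\end{lemma}

\begin{proof}
Call an epoch successful if $e_{w,t_0}\le y_0$. By Observation~\ref{obs:visit}, this has probability at least $1/40$ under $\Pr_{t_0}$. Suppose that a successful epoch is followed by one that starts with a pushed visit, in slot $t_0'$. Then $t_0'\ge y_0$, so $S_w$ meets $(t_0,t_0']$. There are at most $|S_w|$ such epochs. Every other successful epoch is the last epoch or is followed by an active visit. Since the first visit to $w$ is active, the number of these is at most the number of active visits. Observation~\ref{obs:tower} and Lemma~\ref{lem:active} give $\E M\le40(1+144)\E|S_w|$.
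\end{proof}

\begin{definition}[Long visits and threats]
Inner visit $i$ of an epoch is \emph{long} if
\[
G_{v_i,t_i}(y_i)-G_{v_i,t_i}(y_{i-1})\ge\frac1{40k}.
\]
Suppose that an epoch with base $y_0$ is current at the beginning of slot $t$. A \emph{threat} to this epoch is an active visit in slot $t$ to a proper ancestor $v$ of $w$ such that $t<y_0$ and $F_{v,t}(y_0)<1/10$.
\end{definition}

The next lemma is the only place where we use the distribution of the coins.

\begin{lemma}\label{lem:coins}
$\E[\#\text{inner visits}]\le2\,\E[\#\text{long visits}]+2^{-k}\,\E[\#\text{threats}]$.
\end{lemma}

\begin{proof}
Regard all the variables $J_{u,s}$ as drawn in advance. Fix a proper ancestor $v$ of $w$ and a slot $t$. Condition on the input and on every coin except $J=J_{v,t}$. This determines the state before slot $t$, the argument $g$ with which $v$ is called (if it is called), and whether $v$ makes a threat in slot $t$. It also determines the kind of visit that each vertex would have if it were visited in slot $t$.

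Let $A$ be the event that $w$ has an inner visit with source $v$ in slot $t$. Suppose that $A$ holds for some value of $J$, and let $j$ be the least such value. Let $h'$ be the old horizon of $w$. Then $q_{v,t}(j)>\max\{g,h'\}$, and no active vertex between $v$ and $w$ draws a candidate above $q_{v,t}(j)$. The old horizons on the $v$-$w$ path are at most $h'$. Thus for every $J\ge j$, the whole path is visited and receives horizon $q_{v,t}(J)$. It follows that $A$ is exactly the event $J\ge j$.

Since $q_{v,t}(j)>h'$, we have $G_{v,t}(h')<\frac1{20}+\frac j{40k}$. The visit is therefore long whenever $J\ge j+1$. If $j<k$, this has half the probability of $A$. If $j=k$, then $A$ has probability $2^{-k}$. In that case the visit to $v$ is a threat, by Lemma~\ref{lem:candidates} and the inequalities $t<y_0\le h'<q_{v,t}(k)$. Taking expectations and summing over $v$ and $t$ proves the lemma.
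\end{proof}

\begin{lemma}\label{lem:long}
$\E[\#\text{long visits}]\le40k\,\E M$.
\end{lemma}

\begin{proof}
For inner visit $i$ of an epoch, let $B_i$ be the event that
\[
y_{i-1}<e_{v_i,t_i}\le y_i\quad\text{and}\quad e_{v_i,t_i}\le z_{v_i,t_i}.
\]
A long visit has $\Pr_{t_i}(B_i)\ge1/(40k)$. By Observation~\ref{obs:tower}, it suffices to show that at most one of these events holds in each epoch.

\begin{claim}\label{claim:up}
If $B_i$ holds and $i<j\le\ell$, then $v_j$ is an ancestor of $v_i$.
\end{claim}

\begin{proof}[Proof of claim]
Let $Q$ be the $v_i$-$w$ path. We first show that no vertex $u\in Q$ is interrupted in a slot $s\in(t_i,t_\ell]$. The vertex $u$ was visited in slot $t_i$, and $S_u\subseteq S_{v_i}$. By Lemma~\ref{lem:interrupt}, an interruption would give $\Pr_s(e_{v_i,t_i}\le s)\ge4/5$. Then \eqref{eq:epoch} would give $z_{v_i,t_i}\le s<y_0<e_{v_i,t_i}$, contrary to $B_i$.

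We now show by induction on $s\in[t_i,t_\ell]$ that the vertices of $Q$ have a common horizon after slot $s$. This holds for $s=t_i$. Let $s>t_i$, and let $h$ be the common horizon before slot $s$. If $v_i$ is not visited in slot $s$, nothing on $Q$ changes. If it is visited, then it is called with $g>h$, because it is not interrupted. All of $Q$ is then visited. The visit to $w$ is inner and hence pushed, so $F_{w,s}(h)\ge1/40$. By Observation~\ref{obs:nested}, $F_{u,s}(h)\ge1/40$ for every $u\in Q$. Thus every vertex of $Q$ is pushed and receives horizon $g$.

In particular, $v_i$ and $w$ have the same horizon after slot $t_j$, and $v_i$ is pushed in that slot. The source $v_j$ therefore lies above $v_i$.
\end{proof}

Suppose that $B_i$ holds and $j>i$. By Claim~\ref{claim:up}, $e_{v_i,t_i}$ belongs to $S_{v_j}\cup\{N+1\}$. It also exceeds $y_0>t_j$. Hence $e_{v_j,t_j}\le e_{v_i,t_i}\le y_i\le y_{j-1}$, and $B_j$ fails.
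\end{proof}

\begin{lemma}\label{lem:threats}
$\E[\#\text{threats}]\le254\,D\,\E M$.
\end{lemma}

\begin{proof}
Fix a proper ancestor $v$ of $w$. We divide its threats to each epoch into groups. Let the first ungrouped threat occur in slot $\alpha$, and let $y_0$ be the base of the epoch. Let $\sigma$ be the first slot after $\alpha$ in which an admitted request with deadline at most $y_0$ arrives in $\cT_v$, or $\infty$ if there is none. Put $\beta=\min\{\sigma,y_0\}$. The group consists of the threats by $v$ to this epoch in the slots $[\alpha,\beta)$. Let $K$ be the total number of groups of $v$; note that $K\le N$.

If $\sigma<\infty$, Observation~\ref{obs:nested} gives $\Pr_\sigma(S_v\cap(\alpha,y_0]\ne\varnothing)\ge9/10$. Therefore
\[
\tfrac9{10}\Pr\nolimits_\alpha(\sigma<\infty)\le F_{v,\alpha}(y_0)<\tfrac1{10}.
\]
All threats to the epoch occur before slot $y_0$, so a group with $\sigma=\infty$ is the last group of its epoch. It follows that $\E K\le\E M+\frac19\E K$, that is, $\E K\le\frac98\E M$.

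Next, $|S_v\cap(\alpha,\beta)|\le2$. Otherwise, apply Observation~\ref{obs:private} to the middle one of three elements. This gives an admitted request in $\cT_v$ whose window lies inside $(\alpha,\beta)$, contradicting the definition of $\sigma$.

The values of $\alpha$ and $\beta$ for the $i$-th group are stopping times, if we set both to $\infty$ when $K<i$. By Lemma~\ref{lem:active}, the expected size of the $i$-th group is at most $(1+40+2\cdot92)\Pr(K\ge i)$. Summing over $i$, the expected number of threats by $v$ is at most $225\,\E K\le254\,\E M$. Finally, $w$ has at most $D$ proper ancestors.
\end{proof}

Every visit to $w$ either starts an epoch or is inner. By Lemmas~\ref{lem:coins}, \ref{lem:long} and~\ref{lem:threats}, the expected number of visits is at most
\[
(1+80k+254\,D2^{-k})\,\E M.
\]
Since $D2^{-k}\le1$, Lemma~\ref{lem:epochs} now gives Lemma~\ref{lem:visits}.

\subsection{Charging against OPT}\label{sec:charge}

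\begin{proof}[Proof of Lemma~\ref{lem:opt}]
Write $S_w=\{s_1<s_2<\cdots\}$, and take for each $s_i$ the window given by Observation~\ref{obs:private}. The windows of $s_i$ and $s_{i+2}$ lie strictly on opposite sides of $s_{i+1}$. The windows with odd index are thus pairwise disjoint, and OPT transmits $w$ during each of them. So OPT transmits $w$ at least $|S_w|/2$ times, which proves the first statement.

If a request is live in its deadline slot $t$, then the root is visited and receives a horizon of at least $t+1$. The request is then served, by Observation~\ref{obs:visit}. Hence ALG pays a penalty for $\rho$ only if $\Pr_s(\text{OPT serves }\rho)<9/10$ for some $s\in[a_\rho,d_\rho]$. Conditioned on the history of the first such slot, OPT pays the same penalty with probability more than $1/10$. Applying Observation~\ref{obs:tower} to each possible request and summing proves the second statement.
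\end{proof}

\section{The $O(\log H)$-competitive Algorithm}\label{sec:cat}

We prove Theorems~\ref{thm:cat} and~\ref{thm:det} by replacing each path of the partition with a set of siblings, one for each rounded prefix cost. The rounding is the doubling used for aggregation on a path~\cite{BBB21}. Height reductions in a similar spirit appear in work on group Steiner trees~\cite{CEK06}.

For a set $X$ of vertices in a weighted rooted forest $\mathcal F$, let $\mathrm{span}_{\mathcal F}(X)$ be the total cost of the set formed by $X$ and all its ancestors.

\begin{lemma}\label{lem:flatten}
There are a weighted rooted forest $\mathcal F$ with at most $H$ levels and a map $\varphi:V\to V(\mathcal F)$ such that, for every $X\subseteq V$,
\[
\mathrm{span}_{\cT}(X)\le\mathrm{span}_{\mathcal F}(\varphi(X))\le4\,\mathrm{span}_{\cT}(X).
\]
\end{lemma}

\begin{proof}
Let $\cP$ be a partition into paths that attains $H$. For $v$ on the path $P\in\cP$, let $x(v)$ be the cost of the part of $P$ from its top vertex to $v$, inclusive. Let $\hat x(v)$ be $x(v)$ rounded up to an integer power of two, with $\hat x(v)=0$ if $x(v)=0$. Set $\varphi(v)=(P,\hat x(v))$. These pairs are the vertices of $\mathcal F$, and the cost of a pair is its second coordinate. If $r\in P$, the pairs of $P$ are roots. Otherwise their parent is $\varphi(u)$, where $u$ is the parent in $\cT$ of the top vertex of $P$. The forest has at most $H$ levels.

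Let $Y$ consist of $X$ and its ancestors in $\cT$. Let $Y'$ consist of $\varphi(X)$ and its ancestors in $\mathcal F$. Then $Y'\subseteq\varphi(Y)$. For each path $P$ meeting $Y$, let $u_P$ be the deepest vertex of $P\cap Y$, so that $c(Y)=\sum_Px(u_P)$. The root path of some vertex of $X$ has $u_P$ as its last vertex on $P$, and hence $\varphi(u_P)\in Y'$. The nonzero costs of the pairs of $P$ in $Y'$ are distinct powers of two, each at most $\hat x(u_P)$. Their sum is therefore at least $x(u_P)$ and at most $2\hat x(u_P)\le4x(u_P)$. Summing over $P$ proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:cat} and~\ref{thm:det}]
Move each request $\rho$ to $\varphi(v_\rho)$. The trees of $\mathcal F$ form independent instances, and we run an $R$-competitive algorithm on each. Whenever one of these serves a set of requests, transmit the smallest rooted subtree of $\cT$ containing their original locations. By the left inequality of Lemma~\ref{lem:flatten}, we pay no more than the simulated algorithms. By the right inequality, their optima sum to at most $4\,\opt$. The resulting algorithm is $4R$-competitive.

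Theorem~\ref{thm:depth} allows $R=O(\log(H+1))$, which proves Theorem~\ref{thm:cat}. MLAP-D on trees with at most $H$ levels has a deterministic $H$-competitive algorithm (\cite{McM21}; \cite[Theorem~1]{ACKPZ26}), which proves Theorem~\ref{thm:det}.
\end{proof}

\section{Conclusion}

The randomized competitive ratio of multi-level aggregation, with deadlines or waiting costs, is at most logarithmic in the caterpillar dimension. We have not determined whether a constant ratio is possible. In our analysis, the depth enters only through the sum over ancestors in Lemma~\ref{lem:threats}. One way to remove it might be to coordinate the horizons of vertices whose forecasts are similar. It also remains open whether a ratio of $o(D)$ can be achieved deterministically or in polynomial time.

\begin{thebibliography}{99}\small

\bibitem{ACKPZ26} S. Ahmadian, S. Chawla, R. Kumar, M. Purohit, and S. Zhang. Multi-level aggregation via dual fitting: An $O(D)$-competitive algorithm. arXiv:2608.04258, 2026.

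\bibitem{AI26} Y. Azar and L. Iluz. Beyond monotone delays for multi-level aggregation. In \emph{ESA}, 2026.

\bibitem{AT19} Y. Azar and N. Touitou. General framework for metric optimization problems with delay or with deadlines. In \emph{FOCS}, 2019.

\bibitem{AT20} Y. Azar and N. Touitou. Beyond tree embeddings: a deterministic framework for network design with deadlines or delay. In \emph{FOCS}, 2020.

\bibitem{Bar96} Y. Bartal. Probabilistic approximation of metric spaces and its algorithmic applications. In \emph{FOCS}, 1996.

\bibitem{BMV09} L. Becchetti, A. Marchetti-Spaccamela, A. Vitaletti, P. Korteweg, M. Skutella, and L. Stougie. Latency-constrained aggregation in sensor networks. \emph{ACM Transactions on Algorithms} 6(1), 2009.

\bibitem{BBB20} M. Bienkowski, M. B\"ohm, J. Byrka, M. Chrobak, C. D\"urr, L. Folwarczn\'y, \L. Je\.z, J. Sgall, N. K. Thang, and P. Vesel\'y. Online algorithms for multilevel aggregation. \emph{Operations Research} 68(1):214--232, 2020. Preliminary version in \emph{ESA}, 2016.

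\bibitem{BBB21} M. Bienkowski, M. B\"ohm, J. Byrka, M. Chrobak, C. D\"urr, L. Folwarczn\'y, \L. Je\.z, J. Sgall, N. K. Thang, and P. Vesel\'y. New results on multi-level aggregation. \emph{Theoretical Computer Science} 861, 2021.

\bibitem{BFNT17} N. Buchbinder, M. Feldman, J. Naor, and O. Talmon. $O(\text{depth})$-competitive algorithm for online multi-level aggregation. In \emph{SODA}, 2017.

\bibitem{CEK06} C. Chekuri, G. Even, and G. Kortsarz. A greedy approximation algorithm for the group Steiner problem. \emph{Discrete Applied Mathematics} 154(1), 2006.

\bibitem{GKP22} A. Gupta, A. Kumar, and D. Panigrahi. Caching with time windows and delays. \emph{SIAM Journal on Computing} 51(4), 2022.

\bibitem{KMPS26} T. Kesselheim, M. Molinaro, K. Patton, and S. Singla. Online algorithms via minimax and posterior matching. arXiv:2608.01616, 2026.

\bibitem{LS93} N. Linial and M. Saks. Low diameter graph decompositions. \emph{Combinatorica} 13(4), 1993.

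\bibitem{LRLT26} T. Lu, R. Ren, S. Liu, and K. Tang. Online multi-level aggregation and subadditive batching with maximum delay. arXiv:2608.06796, 2026.

\bibitem{MPRS24} M. Mari, M. Paw\l owski, R. Ren, and P. Sankowski. Online multi-level aggregation with delays and stochastic arrivals. In \emph{ISAAC}, 2024.

\bibitem{Mat99} J. Matou\v{s}ek. On embedding trees into uniformly convex Banach spaces. \emph{Israel Journal of Mathematics} 114, 1999.

\bibitem{McM21} J. McMahan. A $D$-competitive algorithm for the multilevel aggregation problem with deadlines. arXiv:2108.04422, 2021.

\bibitem{TL25} A. Turoczy and Y.-S. Lin. Improved and parameterized algorithms for online multi-level aggregation: A memory-based approach. arXiv preprint, November 2025. Conference version in \emph{SWAT}, 2026.

\bibitem{Yao77} A. C.-C. Yao. Probabilistic computations: Toward a unified measure of complexity. In \emph{FOCS}, 1977.

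\end{thebibliography}

\appendix

\section{Proof of Theorem~\ref{thm:depth}}\label{app:reduction}

Let $R=O(\log(D+2))$ be the ratio in Theorem~\ref{thm:slotted}, and let $n=|V|$. We give a $3(8R+4)$-competitive algorithm for MLAP-D and MLAP. Waiting costs are represented by deadlines with penalties, as Gupta, Kumar and Panigrahi~\cite{GKP22} did for caching.

\subsection*{Separating distance classes}

Let $p(v)$ be the cost of the $r$-$v$ path. Requests at vertices with $p(v)=0$ are served on arrival at no cost. For $i\in\mathbb Z$, a vertex $v$ and its requests belong to \emph{class} $i$ if $2^i<p(v)\le2^{i+1}$. Let $\opt_i$ be the optimal cost for the requests of class $i$ alone.

\begin{lemma}\label{lem:classes}
$\sum_i\opt_i\le3\,\opt$.
\end{lemma}

\begin{proof}
For a subtree $T$ transmitted by OPT, let $T_i$ be the union of the root paths of its vertices of class $i$. The trees $T_i$ serve the requests of class $i$ at the same times as OPT. It therefore suffices to prove $\sum_ic(T_i)\le3c(T)$.

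Associate with $v$ the interval $(p(v)-c(v),p(v)]$. Let $f(x)$ and $f_i(x)$ count the vertices of $T$ and of $T_i$, respectively, whose interval contains $x$. The vertices counted by $f_i(x)$ have disjoint subtrees, and each subtree contains a vertex of $T_i$ of class $i$. Hence $f_i$ is nondecreasing on $(0,2^i]$, and
\[
c(T_i)=\int_0^{2^{i+1}}f_i(x)\,dx\le2\int_{2^{i-1}}^{2^i}f(x)\,dx+\int_{2^i}^{2^{i+1}}f(x)\,dx.
\]
The right-hand sides sum to $3\int_0^\infty f(x)\,dx=3c(T)$.
\end{proof}

We run a separate algorithm for each class and merge simultaneous transmissions. It remains to be $(8R+4)$-competitive on one class. From now on, $\opt$ refers to that class, and all costs are scaled so that its vertices satisfy $1<p(v)\le2$. Let $T^*$ be the union of their root paths, so $c(T^*)\le2n$.

\subsection*{Periods, blocks and proxies}

A \emph{period} begins with the arrival of the first request that belongs to no earlier period. In MLAP-D, it ends when one of its requests first reaches its deadline. In MLAP, it ends at the first time $\tau$ at which its requests satisfy $\sum_\rho\omega_\rho(\tau)=1$. The period contains all requests that arrive from its beginning to its end, inclusive. Periods occupy disjoint time intervals. For each period, OPT either serves one of its requests during the period or pays waiting cost at least $1$ for them. The number $Z$ of periods therefore satisfies
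\begin{equation}\label{eq:periods}
Z\le\opt.
\end{equation}

A \emph{block} consists of $n$ consecutive periods; the last block may be incomplete. At the end of a complete block we transmit $T^*$, which serves all pending requests.

The requests of one period at one vertex $v$ form a \emph{bundle}. When the period ends, at time $\tau$, we define times $\tau\le\theta_1\le\dots\le\theta_{2n}$ for each bundle. In MLAP-D, they all equal the earliest deadline in the bundle. In MLAP, $\theta_j$ is the first time $t$ at which
\[
W(t)=\sum_{\rho\text{ in the bundle}}\big(\omega_\rho(t)-\omega_\rho(\tau)\big)
\]
reaches $j/n$. We issue $2n$ \emph{proxy} requests at $v$, with windows $[\tau,\theta_j]$ and penalty $1/n$ each.

\subsection*{The simulation}

Each block has its own copy of the slotted algorithm. The period ends of the block and the times $\theta_j$ of its bundles are \emph{marked} as they become known. There are at most $L=n+2n^3$ marked times. We assign slots to them online, preserving their order. Start with the sentinels $0$ and $2^L$, and give each new time the midpoint of the slots of its two neighbors. After $j$ insertions, every gap is a power of two and is at least $2^{L-j}$. All slots are thus integers. The proxies form a slotted input with $N=2^L$, $m=2n^3$ and $\pi=1/n$. This input depends only on the original instance and not on any coins, so Theorem~\ref{thm:slotted} applies to it.

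When a marked time $t$ is reached, we first issue the new proxies if a period ends at $t$. We then advance the slotted algorithm through the slot of $t$ and transmit the union of the subtrees it outputs. Times marked later exceed $t$, so no proxy ever arrives in a slot that has been processed. A proxy served in one of the newly processed slots has been issued by time $t$. Its deadline is a marked time not processed before, and so is at least $t$. Hence, whenever the slotted algorithm serves a proxy, we transmit its vertex within the real window of the proxy.

If a bundle is still unserved after this step at its time $\theta_{2n}$, we transmit its root path. In particular, all deadlines are met in MLAP-D. The simulation is abandoned at the end of a complete block.

Let $\alg'$ be the total cost of the slotted algorithms over all blocks, each run to completion on its input. Let $\opt'$ be the sum of the optima of these inputs. Then $\E[\alg']\le R\cdot\opt'$.

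\begin{lemma}\label{lem:simalg}
$\alg\le2\,\alg'+4Z$.
\end{lemma}

\begin{proof}
The simulated transmissions cost at most the transmission cost in $\alg'$. The copies of $T^*$ cost at most $2Z$. The waiting cost incurred by requests up to the ends of their periods is at most $Z$.

Consider a bundle served at time $t\le\theta_{2n}$, and let $j$ be the number of its times $\theta_i$ that are less than $t$. The slotted algorithm pays the penalties of these $j$ proxies, and the waiting cost of the bundle after its period is at most $(j+1)/n$. If we transmit the root path of the bundle separately, at cost at most $2$, then all $2n$ penalties are paid, and they total $2$. The bundle thus costs at most twice its penalties plus $1/n$. There are at most $nZ$ bundles.
\end{proof}

\begin{lemma}\label{lem:simopt}
$\opt'\le2\,\opt+2Z$.
\end{lemma}

\begin{proof}
Cut the time axis at the ends of the complete blocks, and assign each transmission of OPT to the block in whose part it lies. Replace a transmission at time $s$ by two copies within its block. One is at the first period end at or after $s$, and the other is at the last marked time at or before $s$. Omit a copy if no such time exists. Also transmit $T^*$ at the end of every complete block. The total transmission cost is at most twice that of OPT plus $2Z$.

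Consider a bundle at $v$ whose period ends at $\tau$. If OPT transmits $v$ during the period, the copy at $\tau$ serves all its proxies. Otherwise OPT serves the whole bundle at a single time $s>\tau$. Our solution then transmits $v$ at a marked time in $[\tau,s]$, either through the second copy or through $T^*$ if the block ends before $s$. Only proxies with $\theta_j<s$ can remain unserved. In MLAP-D there are none. In MLAP their penalties total at most $W(s)$, which is at most the waiting cost that OPT pays for the bundle.
\end{proof}

By Lemmas~\ref{lem:simalg} and~\ref{lem:simopt} and inequality~\eqref{eq:periods}, on each class we have
\[
\E[\alg]\le2R\,(2\,\opt+2Z)+4Z\le(8R+4)\,\opt.
\]
Summing over the classes and applying Lemma~\ref{lem:classes} proves Theorem~\ref{thm:depth}.\qed

\end{document}
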